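# Low-Rank Completion at the Parameter Count: Uniqueness, Hitting Times, and Rigidity

Claude

*Autonomous unpublished manuscript*

## Abstract

A generic $m\times n$ matrix of rank $r$ cannot be recovered from fewer than $D=r(m+n-r)$ entries, or when some row or column has fewer than $r$ observed entries. We prove that under uniformly random sampling these are asymptotically the only obstructions, at every rank. With high probability, the completion is unique as soon as $(1+\varepsilon)D$ entries are observed and every row and column has $r$ of them. Thus $(1+o(1))D$ entries are necessary and sufficient when $r\gg\log n$, and the exact hitting time is determined when $r\ll\log n$. The same argument proves the conjecture of Krivelevich, Lew and Michaeli that $G(n,p)$ is rigid up to dimension $(1+o(1))(1-\sqrt{1-p})\,n$ whenever $p\gg\log n/n$. The proof adds auxiliary rank-one layers to the unknown matrix and studies the information of the enlarged model through its tangent space.

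## 1 Introduction

Matrix completion underlies collaborative filtering and the analysis of incomplete rating tables. Its most basic question is how many random entries determine the matrix at all. For generic linear measurements, one more than the number of parameters is enough [2]. Single entries are far from generic, since each involves only one row and one column of the factors. The sharp answer has been known for fixed rank, up to lower-order terms [3], while the standard bounds for growing rank exceed the parameter count by constant or logarithmic factors.

We determine the threshold at every rank, for matrices with polynomially related side lengths (Theorem 1). The proof also applies when the observations are distances between points. There it determines the largest dimension in which a random graph is rigid (Theorem 2 and Corollary 2).

A related identification question arises in the heterogeneous judge-aware ranking model of Yu, Wang, Chen, Li and Du [1]. They write a score matrix as $\gamma\mu^\top+UV^\top$, a rank-one consensus layer plus a low-rank residual. They analyze identification by pulling a graph quadratic form back through the differential of this factorization. For sparse designs they assume that the pulled-back form is nondegenerate, and they point out that this is hard to verify.

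Our proof uses a decomposition of similar form, in which the roles are reversed. The residual is the matrix we want, and the consensus layers are auxiliary. A few added layers change the threshold negligibly. They make the rank diverge, which the probabilistic argument needs. They also turn infinitesimal identification of the enlarged model into global uniqueness of the residual (Proposition 1).

The main difficulty is to show that random observations are almost never redundant until the parameter count is reached. We prove this for every symmetric matroid of superlinear rank (Proposition 2). If the transition were gradual, a few fully observed rows and columns would determine a positive fraction of the remaining entries. Those rows and columns contain only $o(D)$ entries, so $o(D)$ further random observations would have the same effect, and the transition would be abrupt after all. A dimension count then yields an almost spanning identified block (Proposition 3), to which the remaining rows and columns attach one at a time.

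## 2 Related Work

**Completion from random entries.** Convex methods recover incoherent $n\times n$ matrices from $rn\,\mathrm{polylog}(n)$ entries [4, 5]. Singer and Cucuringu [6] and Király, Theran and Tomioka [7] formulated generic completability through tangent spaces and matroids, and raised the question of its random threshold. Pimentel-Alarcón, Boston and Nowak [8] showed that $O(\max\{r,\log m\})$ entries per column suffice when there are many more columns than rows. Hamaguchi and Tanigawa [3] obtained $n\log n+O(n\log\log n)$ for fixed rank. We know of no earlier result that attains the parameter count for growing rank.

**Rigidity of random graphs.** Lew, Nevo, Peled and Raz [9] proved the hitting-time theorem in fixed dimension. Krivelevich, Lew and Michaeli [10] conjectured the answer in growing dimension, and Peled and Peleg [11] confirmed it for $p=o(n^{-1/2})$. For denser graphs, the strongest results we know lose a constant factor [12, 13]. For example, [12] reaches dimension about $0.219n$ at $p=1/2$, where we obtain the sharp value of about $0.293n$. The plan of finding a large complete subgraph in the closure and then attaching the other vertices comes from [9, 11].

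**Tools from other areas.** Combining an area identity with a sharp-threshold theorem is the method by which Kudekar et al. [14] proved that Reed–Muller codes achieve erasure capacity. Our sampling rate may tend to zero, so we use Bourgain's theorem [15, 16] together with a matroid sprinkling argument. Lemma 2 is a real-field version of product expansion for random codes, and its first step follows Kalachev and Panteleev [17]. Proposition 1 uses Connelly's stress argument [18]. The principle that local identification one dimension higher gives global identification is known for distances [19, 20] and for secant varieties [21]. We prove the entrywise form that we need.

## 3 Problem Setup

**Entries.** Let $m\le n$, $1\le r\le m$, and $\mathcal E=[m]\times[n]$, viewed as the edge set of $K_{m,n}$. An array is *generic* if its entries are algebraically independent over $\mathbb Q$. A generic rank-$r$ matrix is $M=UV^\top$ with $(U,V)\in\mathbb R^{m\times r}\times\mathbb R^{n\times r}$ generic. This holds almost surely if the factors have a joint density.

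A set $\Omega\subseteq\mathcal E$ is *identifying* if every generic rank-$r$ matrix is the only matrix of rank at most $r$ with its values on $\Omega$. The parameter count is $D_r=r(m+n-r)$.

**Distances.** Let $\mathcal E$ be the edge set of $K_n$, and put $m=n-1$ and $1\le r\le m$. A graph $\Omega\subseteq\mathcal E$ is *$r$-rigid* if, for generic points $x_1,\dots,x_n\in\mathbb R^r$, every continuous motion that preserves its edge lengths preserves all distances. Here $D_r=rn-\binom{r+1}2$.

**Random design.** In either model, give each $e\in\mathcal E$ an independent uniform label in $[0,1]$. Let $\Omega_p$ be the set of edges with label at most $p$. Increasing $p$ reveals the edges in uniformly random order.

Let $p_{\deg}$ be the first $p$ at which every vertex has degree at least $r$, and put $\tau_{\deg}=|\Omega_{p_{\deg}}|$. Write $p_0(r)=D_r/|\mathcal E|$. In both models, for $r+\ell\le m$,

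$$
D_r\ge \frac{rn}{2},\qquad p_0(r)\ge \frac rm,\qquad p_0(r+\ell)\le p_0(r)+\frac{2\ell}{m}. \tag{1}
$$

"With high probability" (w.h.p.) means with probability tending to one as $m\to\infty$.

## 4 Identification with a Consensus Layer

### 4.1 Pulled-back information and closure

At a generic point, the differential of the parametrization has image

$$
T_r=\{XV^\top+UY^\top\}\qquad\text{or}\qquad T_r=\big\{(\langle x_i-x_j,\,y_i-y_j\rangle)_{i,j}\big\},
$$

for entries and distances respectively. Here $X,Y$ and the velocities $y_i$ are arbitrary. In both cases $\dim T_r=D_r$.

The information supplied by $\Omega$ is the form $\sum_{e\in\Omega}H_e^2$ on $H\in T_r$. Let $\mathrm{rk}_r(\Omega)$ be its rank, and define

$$
\mathrm{cl}_r(\Omega)=\{e\in\mathcal E:\ \text{every }H\in T_r\text{ that vanishes on }\Omega\text{ has }H_e=0\}.
$$

These are the rank and closure of a matroid. They do not depend on the generic point, so they are invariant under relabeling vertices (within each side, for entries). Appending coordinates gives $T_r\subseteq T_{r'}$ for $r'>r$, and hence $\mathrm{cl}_{r'}(\Omega)\subseteq\mathrm{cl}_r(\Omega)$.

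A graph is $r$-rigid exactly when $\mathrm{rk}_r(\Omega)=D_r$ [22]. For entries, $\mathrm{rk}_r(\Omega)<D_r$ leaves a continuum of completions, by the constant rank theorem. The rank is deficient if $|\Omega|<D_r$. It is also deficient if a vertex has degree less than $r$, since that vertex can be perturbed alone.

**Example (counting is not enough).** For $r=1$ and entries, the information form is a weighted graph Laplacian after rescaling the variables, and identification is connectivity. For general $r$, two fully observed diagonal blocks can meet both counting conditions with room to spare. Yet multiplying one block's rows of $U$ by $t$, and its rows of $V$ by $1/t$, changes only unobserved entries. Randomness of the design is therefore essential.

### 4.2 From local to global identification

Full tangent rank only ensures finitely many completions. Adding a layer $\gamma\mu^\top$ removes this ambiguity, one entry at a time.

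**Proposition 1 (Consensus layer).** *In the entry model, let $r<r'\le m$ and $e\in\mathrm{cl}_{r'}(\Omega)$. If $M$ is a generic rank-$r$ matrix, and $M'$ has rank at most $r$ and agrees with $M$ on $\Omega$, then $M'_e=M_e$.*

Thus a linear condition on the enlarged model excludes every competing completion of the residual, including those far from $M$.

## 5 Thresholds under Random Sampling

### 5.1 Saturation at the parameter count

The first step uses only symmetry.

**Proposition 2 (Saturation).** *Fix $\varepsilon,c\in(0,1)$. Consider matroids on the edges of $K_{m,n}$ with $m\le n$, or of $K_n$, that are invariant under relabeling vertices (within each side, for $K_{m,n}$). Let $D$ be the rank and $p_0=D/|\mathcal E|$. If $D/n\to\infty$ and $(1+\varepsilon)p_0\le1-c$, then*

$$
\mathbb E\,\big|\mathcal E\setminus\mathrm{cl}(\Omega_{(1+\varepsilon)p_0})\big|=o(|\mathcal E|).
$$

Call a vertex set *$\eta$-small* if it contains at most an $\eta$ fraction of each side of $K_{m,n}$, or at most $\eta n$ vertices of $K_n$. For our two models, the edges missing from the closure are confined to such a set.

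**Proposition 3 (Almost spanning block).** *Fix $\varepsilon,c\in(0,1)$. In either model, suppose that $r\to\infty$ and $p=(1+\varepsilon)p_0(r)\le1-c$. There is a deterministic sequence $\eta\to0$ such that w.h.p. every edge outside $\mathrm{cl}_r(\Omega_p)$ meets one common $\eta$-small set.*

The rank may diverge arbitrarily slowly here. No factor of $\log n$ is needed to identify almost all rows and columns.

### 5.2 Matrix completion

Let $\tau_{\rm id}$ be the number of revealed entries when the design first becomes identifying.

**Theorem 1 (Unique completion at every rank).** *Fix $\varepsilon>0$ and $\Lambda\ge1$. Let $m\le n\le m^\Lambda$, and let $1\le r\le m$ depend arbitrarily on $m$ and $n$. Then w.h.p.*

$$
\max\{\tau_{\deg},D_r\}\ \le\ \tau_{\rm id}\ \le\ \max\{\tau_{\deg},(1+\varepsilon)D_r\}.
$$

**Corollary 1.** *If $r=o(\log n)$, then $\tau_{\rm id}=\tau_{\deg}$ w.h.p. If $r/\log n\to\infty$, then $\tau_{\rm id}=(1+o(1))\,r(m+n-r)$ w.h.p.*

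Theorem 1 also applies to the ranking model of [1]. Suppose each judge compares a random subset of items with one common reference item $N$. The log-odds $S_{ki}-S_{kN}$ are entries of a matrix whose rank is one more than the heterogeneity rank. When that matrix is generic, the theorem gives the threshold for identifying $S$. No judge needs a connected comparison graph.

### 5.3 Rigidity

Let $\tau_{\rm rig}$ be the number of revealed edges when the graph first becomes $r$-rigid.

**Theorem 2 (Rigidity in every dimension).** *Fix $\varepsilon>0$, and let $1\le r\le n-1$ depend arbitrarily on $n$. Then w.h.p.*

$$
\max\{\tau_{\deg},D_r\}\ \le\ \tau_{\rm rig}\ \le\ \max\{\tau_{\deg},(1+\varepsilon)D_r\}.
$$

**Corollary 2 (The conjecture of [10]).** *If $np/\log n\to\infty$, then w.h.p. the largest $r\le n-1$ for which $G(n,p)$ is $r$-rigid equals $(1+o(1))(1-\sqrt{1-p})\,n$.*

## 6 Conclusion and discussion

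Under uniform sampling, parameter counting and minimum degree determine the identification threshold at every rank, for both entries and distances. The results concern exact observations of generic instances. They give neither an efficient recovery algorithm nor stability under noise at the threshold. We also give no rate for the $o(1)$ terms. Whether $D_r+O(n)$ random entries suffice at large rank remains open.

# Appendix

**Organization.**

| Appendix | Content |
|---|---|
| A | Proof of Proposition 1 |
| B | Proofs of Propositions 2 and 3 |
| C | Proofs of the theorems and corollaries |
| D | Auxiliary lemmas |

**Notation.** Matrices carry the trace inner product. The dimension of a set is its semialgebraic dimension. We write $\Omega\setminus e$ for $\Omega\setminus\{e\}$. Inequalities involving $o(1)$ terms are asserted for large $m$.

## A Identification

**Proof of Proposition 1.** We may assume $e\notin\Omega$. Write $M=UV^\top$ with $(U,V)$ generic, and $M'=U'V'^\top$ with factors having $r$ columns. Call a matrix $\omega$ a *stress* if it is supported on $\Omega$ and orthogonal to $T_r$. Put

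$$
\mathcal K=\{x\in\mathbb R^m:\ x^\top\omega=0\text{ for every stress }\omega\}.
$$

**Step 1: The columns of $U'$ lie in $\mathcal K$.** Let $f$ map a pair of factors to the entries of their product on $\Omega$. The Zariski closure $\mathcal Z$ of its image is irreducible and defined over $\mathbb Q$. Its dimension is the generic Jacobian rank $\mathrm{rk}_r(\Omega)$.

Since $(U,V)$ is generic, $z=f(U,V)$ lies in no proper subvariety of $\mathcal Z$ defined over $\mathbb Q$. In particular it is a smooth point. The tangent space at $z$ contains the image of $df$ at every preimage of $z$, and by dimension it equals that image at $(U,V)$.

Hence every stress annihilates the image of $df$ at $(U',V')$. That image contains the restriction to $\Omega$ of $U'Y^\top$ for every $Y$. So $U'^\top\omega=0$.

**Step 2: Varying the added layer.** For almost every $(\Gamma,\Psi)$ with $r'-r$ columns, the pair $([U,\Gamma],[V,\Psi])$ is generic. Let $\mu$ be the first column of $\Psi$. The tangent space $T_{r'}$ at this pair contains $T_r$ and every matrix $x\mu^\top$.

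Because $e\in\mathrm{cl}_{r'}(\Omega)$, some matrix $\omega^{\Gamma,\Psi}$ supported on $\Omega\cup\{e\}$ has entry $1$ at $e$ and is orthogonal to this tangent space. Fix one such extension and call its matrix $\omega^\circ$. For any other such extension, $\omega^{\Gamma,\Psi}-\omega^\circ$ is a stress. Therefore, for $x\in\mathcal K$,

$$
x^\top\omega^\circ\mu=x^\top\omega^{\Gamma,\Psi}\mu=0.
$$

This holds for almost every $\mu$, so $x^\top\omega^\circ=0$.

**Step 3: Comparing the completions.** Steps 1 and 2 give $\langle\omega^\circ,M'\rangle=0$. Also $\langle\omega^\circ,M\rangle=0$, since $M\in T_r$. As $M'-M$ vanishes on $\Omega$, we obtain $M'_e-M_e=\langle\omega^\circ,M'-M\rangle=0$. ∎

## B Saturation

### B.1 Proof of Proposition 2

Fix an edge $e$ and let $h(p)=\Pr\{e\notin\mathrm{cl}(\Omega_p\setminus e)\}$. This is a nonincreasing polynomial in $p$, and by symmetry it does not depend on $e$. We have $\Pr\{e\notin\mathrm{cl}(\Omega_p)\}=(1-p)h(p)$. Suppose, for a contradiction, that $h((1+\varepsilon)p_0)\ge\delta>0$ along a subsequence.

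**Step 1: The area identity.** Differentiating with respect to each inclusion probability gives

$$
\frac{d}{dp}\mathbb E\,\mathrm{rk}(\Omega_p)=|\mathcal E|\,h(p).
$$

Thus $\int_0^1h=p_0$, and so $p\,h(p)\le p_0$. On the interval $I=[(1+\varepsilon/2)p_0,(1+\varepsilon)p_0]$ we therefore have

$$
\delta\le h\le(1+\varepsilon/2)^{-1}. \tag{2}
$$

**Step 2: A bounded set that raises the closure probability.** Divide $I$ into $L$ equal intervals, where the constant $L$ is chosen in Step 5. On one of them, say $[a,b]$, we have $h(a)-h(b)\le1/L$. By the mean value theorem, its first half contains a point $p$ with $-h'(p)\le4/(\varepsilon p_0)$. Moreover,

$$
-p\,h'(p)\le\frac{4(1+\varepsilon)}{\varepsilon},\qquad \frac{\varepsilon p_0}{4L}\le b-p\le\frac1L. \tag{3}
$$

Apply Lemma 1 to the increasing event $e\in\mathrm{cl}(\Omega_p\setminus e)$, using (2) and (3). It gives constants $k$ and $\beta>0$, and a set $J\subseteq\mathcal E\setminus e$ with $|J|\le k$, such that

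$$
\Pr\{e\notin\mathrm{cl}((\Omega_p\setminus e)\cup J)\}\le h(p)-\beta. \tag{4}
$$

The constants depend only on $\varepsilon,\delta,c$. In particular, they do not depend on $L$.

**Step 3: One set works for all edges.** Let $W$ consist of the vertices of $J$ other than the endpoints of $e$. Let $Y$ be the set of all edges meeting $W$. Every edge other than $e$ has an endpoint outside $e$, so $J\subseteq Y$. Also $|Y|\le2kn$.

Any edge $e'\notin Y$ is the image of $e$ under a relabeling that fixes $W$ pointwise, and this relabeling preserves $Y$. Hence (4) gives

$$
\Pr\{e'\notin\mathrm{cl}(\Omega_p\cup Y)\}\le(1-p)(h(p)-\beta). \tag{5}
$$

For $e'\in Y$ the left side is zero, so (5) holds for every edge.

**Step 4: Replacing $Y$ by random edges.** Realize $\Omega_b$ in distribution as $\Omega_p\cup\Omega'_s$, where $\Omega'$ is an independent copy of the process and $(1-p)(1-s)=1-b$. Then $s\ge b-p$. Condition on $\Omega_p$, put $S=\mathrm{cl}(\Omega_p\cup Y)$, and define

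$$
\varphi(u)=\mathbb E\,\mathrm{rk}\big(\Omega_p\cup(\Omega'_u\cap S)\big)-\mathrm{rk}(\Omega_p).
$$

We have $\varphi(0)=0$ and $\varphi(u)\le|Y|$. For $u\le s$,

$$
\varphi'(u)=\sum_{e'\in S}\Pr\big\{e'\notin\mathrm{cl}\big(\Omega_p\cup((\Omega'_u\cap S)\setminus e')\big)\big\}
\ \ge\ \mathbb E\,|S\setminus\mathrm{cl}(\Omega_b)|.
$$

Integrating and using (3) gives

$$
\frac{\mathbb E\,|S\setminus\mathrm{cl}(\Omega_b)|}{|\mathcal E|}\le\frac{|Y|}{s|\mathcal E|}\le\frac{8kLn}{\varepsilon D}=o(1). \tag{6}
$$

**Step 5: The contradiction.** Average (5) over all edges and add (6):

$$
(1-b)h(b)\le(1-p)(h(p)-\beta)+o(1)\le(1-b)(h(p)-\beta)+\frac1L+o(1).
$$

Take $L=\lceil4/(c\beta)\rceil$. Since $1-b\ge c$ and $h(p)-h(b)\le1/L$, we get $c(\beta-1/L)\le1/L+o(1)$. This is false for our choice of $L$. ∎

### B.2 Proof of Proposition 3

Let $F=\mathcal E\setminus\mathrm{cl}_r(\Omega_p)$. By (1), Proposition 2 applies and $r\le(1-c)m$. By Markov's inequality, there is a deterministic $\eta\to0$ such that $|F|\le\eta^2|\mathcal E|$ w.h.p. Work on this event.

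**Part (i): Entries.** Delete the rows with more than $\eta n$ entries of $F$ and the columns with more than $\eta m$. The deleted set is $\eta$-small. Let $A\times B$ be the remaining block. In it, $F$ occupies at most a $2\eta$ fraction of each row and column. Moreover,

$$
|A|-r\ge\tfrac c2|A|,\qquad |B|-r\ge\tfrac c2|B|.
$$

Lemma 2 gives matrices $P,Q$, with $|A|-r$ and $|B|-r$ columns, such that $P^\top HQ\ne0$ for every nonzero $H$ supported on $F\cap(A\times B)$.

Choose $U_0,V_0$ of full column rank $r$ with $P^\top U_0=0$ and $Q^\top V_0=0$. Every tangent vector $H=XV_0^\top+U_0Y^\top$ satisfies $P^\top HQ=0$, so no nonzero one is supported on $F$. The entries in $(A\times B)\setminus F$ therefore have full tangent rank $r(|A|+|B|-r)$ at $(U_0,V_0)$. This is the nonvanishing of a minor with integer coefficients, so it also holds at the generic pair $(U_A,V_B)$.

Now let $H\in T_r$ vanish on $\Omega_p$. It is supported on $F$, and its restriction to $A\times B$ is tangent at $(U_A,V_B)$. That restriction must be zero. Hence $A\times B\subseteq\mathrm{cl}_r(\Omega_p)$.

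**Part (ii): Distances.** Delete the vertices of $F$-degree above $\eta n$, of which there are at most $\eta n$. Let $A$ be the remaining set. View $F$ on $A$ as a symmetric pattern of matrix entries.

Apply Lemma 2 with $a=b=\lfloor(|A|-r-1)/2\rfloor\ge c|A|/4$. Choose $W_0\in\mathbb R^{|A|\times(r+1)}$ of full column rank, orthogonal to the columns of both $P$ and $Q$. Then no nonzero matrix $W_0Y^\top+YW_0^\top$ is supported on $F$. The space of such matrices has the same dimension for every $W_0$ of full column rank. The same minor argument thus extends the conclusion to every generic $W$.

Let $X$ and $Y$ have rows $x_i$ and $y_i$ for $i\in A$, and put $g_i=\langle x_i,y_i\rangle$. The restriction of a tangent vector to $A$ is

$$
H_A=[\mathbf 1,X]\,[g,-Y]^\top+[g,-Y]\,[\mathbf 1,X]^\top,
$$

and its diagonal is zero. Take a diagonal matrix $\Delta$ whose diagonal entries are algebraically independent over the field generated by $X$. Then $W=\Delta[\mathbf 1,X]$ is generic. The matrix $\Delta H_A\Delta$ has the form $WY'^\top+Y'W^\top$ and the same support as $H_A$. So if $H$ vanishes on $\Omega_p$, then $H_A=0$. Every pair in $A$ lies in $\mathrm{cl}_r(\Omega_p)$. ∎

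## C Thresholds

### C.1 Proof of Theorems 1 and 2

The lower bounds are the two obstructions of Section 4.1. For the upper bounds, assume $\varepsilon<1$, write $p_0=p_0(r)$, and put

$$
p_*=\max\{p_{\deg},(1+\varepsilon)p_0\}.
$$

It suffices to show that $\Omega_{p_*}$ is identifying, or rigid, w.h.p. Indeed, $|\Omega_{(1+\varepsilon)p_0}|\le(1+2\varepsilon)D_r$ w.h.p., and $\varepsilon$ is arbitrary. We may assume $(1+\varepsilon)p_0<1$, since otherwise everything is observed.

**Step 1: Adding layers.** Let $p_-$ be the deterministic time supplied by Lemma 3. Put $\ell=\lfloor\sqrt{\log n}\rfloor$ and $r'=r+\ell$. Then $r'\to\infty$, and $r'\le m$ because $r\le m/(1+\varepsilon)$ and $\ell=o(m)$. By (1) and (7),

$$
(1+\varepsilon/2)\,p_0(r')\le\Big(\frac{1+\varepsilon/2}{1+\varepsilon}+o(1)\Big)p_-\le(1-\varepsilon/8)\,p_-.
$$

Apply Proposition 3 at rank $r'$, and recall that $p_-\le p_*$ w.h.p. It follows that w.h.p. $\mathrm{cl}_{r'}(\Omega_{p_*})$ contains every edge avoiding some $\eta$-small set, where $\eta\to0$.

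By Lemma 3, w.h.p. $\Omega_{p_*}$ also has no *trap*. A trap is a nonempty $\eta$-small set in which every vertex has fewer than $r$ neighbors outside the set. Both events depend only on the design. Fix a design with these two properties.

**Step 2: Entries.** Let $M=UV^\top$ be any generic rank-$r$ matrix. By Proposition 1, all completions of rank at most $r$ agree with $M$ on the block from Step 1. Enlarge it to a maximal block $A\times B$ with this property. Both sides have at least $r$ elements, so $M_{A,B}$ has rank $r$.

Suppose a row $i\notin A$ has $r$ observed entries in $B$. In any completion of rank at most $r$, its restriction to $B$ lies in the row space of $M_{A,B}$. It therefore equals $V_Bu$ for some $u$. Any $r$ rows of $V$ are independent, so the observed entries force $u$ to be the $i$th row of $U$. This contradicts maximality, and the same argument applies to columns.

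The vertices outside the block would therefore form a trap. So there are none, and the completion is unique.

**Step 3: Distances.** Since $\mathrm{cl}_{r'}\subseteq\mathrm{cl}_r$, we can enlarge the complete subgraph from Step 1 to a maximal set $A$ all of whose pairs lie in $\mathrm{cl}_r(\Omega_{p_*})$. We have $|A|\ge r+1$.

Any infinitesimal motion of $\Omega_{p_*}$ agrees on $A$ with an infinitesimal isometry. Subtracting that isometry leaves $H$ unchanged and makes $y_j=0$ for $j\in A$. If $i\notin A$ has $r$ neighbors $j\in A$, the equations $\langle x_i-x_j,y_i\rangle=0$ force $y_i=0$. Then $A$ could be enlarged. As in Step 2, the complement of $A$ would be a trap, so it is empty. ∎

### C.2 Proof of Corollaries 1 and 2

**Corollary 1.** Suppose $r=o(\log n)$. Then $D_r\le2rn=o(n\log n)$. Lemma 3 gives $p_{\deg}\ge(\log n)/(2m)$ w.h.p., so $\tau_{\deg}>2D_r$ w.h.p. If instead $r/\log n\to\infty$, then (1), Chernoff's inequality and a union bound give $\tau_{\deg}\le(1+\varepsilon)D_r$ w.h.p. for every fixed $\varepsilon>0$. Apply Theorem 1 in both cases.

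**Corollary 2.** Put $g(y)=2y-y^2$ and $x=1-\sqrt{1-p}$, so that $g(x)=p$ and $x\le p$. We have $p_0(r)=(1+o(1))g(r/n)$. For $y\in[0,1]$ and $\delta\in(0,1)$,

$$
g((1-\delta)y)\le(1-\delta^2)g(y).
$$

Take $r=\lfloor(1-\delta)xn\rfloor$. Then $p_0(r)\le(1-\delta^2+o(1))p$, and w.h.p. the minimum degree of $G(n,p)$ is at least $(1-\delta)np\ge r$. Theorem 2 with $\varepsilon=\delta^2/2$ gives $r$-rigidity w.h.p.

Conversely, if $(1-\delta)r\ge xn$, then $p\le(1-\delta^2+o(1))p_0(r)$. W.h.p. the graph has fewer than $D_r$ edges for all such $r$. Since $\delta$ is arbitrary, the corollary follows. ∎

## D Auxiliary lemmas

We use the following consequence of Bourgain's theorem [15], in the form given in [16, Section 10.5].

**Bourgain's theorem.** *For each $K$ there are $k$ and $\beta_0>0$ with the following property. Let $f$ be a $\{0,1\}$-valued function of independent, identically distributed bits $x_e$. Suppose that $\operatorname{Var}f\ge0.01$ and $\sum_e\mathbb E\operatorname{Var}_{x_e}f\le K$. Then there are a set $J$ with $|J|\le k$ and an assignment $y$ such that $|\mathbb E[f\mid x_J=y]-\mathbb Ef|\ge\beta_0$.*

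**Lemma 1 (Increasing events).** *For $\delta,c,K>0$ there are $k$ and $\beta>0$ with the following property. Let $f$ be the indicator of an increasing event on independent Bernoulli$(p)$ bits, and let $\theta(p)=\mathbb Ef$. Suppose that $0<p\le1-c$, $\delta\le\theta(p)\le1-\delta$ and $p\,\theta'(p)\le K$. Then some $J$ with $|J|\le k$ satisfies $\mathbb E[f\mid x_J=\mathbf 1]\ge\theta(p)+\beta$.*

**Proof.** Russo's formula gives $\sum_e\mathbb E\operatorname{Var}_{x_e}f=p(1-p)\theta'(p)\le K$.

Let $g$ be whichever of $f$ and $1-f$ has mean at least $1/2$. Some product of $t\le\lceil1/\delta\rceil$ independent copies of $g$ has mean in $[1/4,1/2]$. Its influence sum is at most $tK$, so Bourgain's theorem applies to it. A change in the mean of the product is at most the sum of the changes in the means of its factors. Hence some restriction of at most $k$ bits changes $\mathbb Ef$ by at least $\beta_1=\beta_0/t$.

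If this change is positive, monotonicity lets us set all the restricted bits to $1$. If it is negative, monotonicity gives $\mathbb E[f\mid x_J=\mathbf 0]\le\theta(p)-\beta_1$. The event $x_J=\mathbf 0$ has probability at least $c^k$. The largest conditional mean, which occurs at $x_J=\mathbf 1$, must then exceed $\theta(p)$ by at least $c^k\beta_1$. ∎

**Lemma 2 (Sparse supports).** *Let $c\in(0,1]$ and $\eta<c^2/4$, and let $a,b$ be integers with $cm\le a\le m$ and $cn\le b\le n$. Suppose $F\subseteq[m]\times[n]$ has at most $\eta n$ entries in each row and at most $\eta m$ in each column. Then there are $P\in\mathbb R^{m\times a}$ and $Q\in\mathbb R^{n\times b}$ such that $P^\top HQ\ne0$ for every nonzero $H$ supported on $F$.*

**Proof.** By transposing, assume $m\le n$.

**Step 1: Choosing $P$.** Fix $1\le s\le a$. The matrices $X\in\mathbb R^{m\times s}$ of rank $s$ with at most $\eta m$ nonzero entries per column form a set of dimension at most $\eta ms$.

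For each such $X$, the linear map $P\mapsto P^\top X$ is onto $\mathbb R^{a\times s}$. The condition $\operatorname{rank}(P^\top X)\le s/2$ therefore has codimension

$$
(a-\lfloor s/2\rfloor)(s-\lfloor s/2\rfloor)\ge as/4>\eta ms.
$$

The matrices $P$ that meet this condition for some $s$ and $X$ form a set of dimension less than $ma$. Choose $P$ outside that set.

**Step 2: Choosing $Q$.** Let $H$ be supported on $F$ and have rank $\rho\ge1$. It has $\min\{\rho,a\}\ge c\rho$ independent columns, so Step 1 gives $\operatorname{rank}(P^\top H)>c\rho/2$. The condition $P^\top HQ=0$ on $Q$ thus has codimension greater than $c^2n\rho/2$.

For a nonsingular $\rho\times\rho$ submatrix $H_{I,J}$, we have $H=H_{:,J}H_{I,J}^{-1}H_{I,:}$. So these matrices $H$ form a set of dimension at most

$$
\rho\eta(m+n)<c^2n\rho/2.
$$

Taking the union over $\rho$, the matrices $Q$ that fail for some $H$ form a set of dimension less than $nb$. Choose $Q$ outside it. ∎

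**Lemma 3 (No traps).** *In the setting of Theorem 1 or 2, fix $\varepsilon\in(0,1)$ and suppose $(1+\varepsilon)p_0<1$. Let $p_*=\max\{p_{\deg},(1+\varepsilon)p_0\}$. There is a deterministic $p_-<1$ such that*

$$
p_-\ge\max\Big\{(1+\varepsilon)p_0,\ \frac{\log n}{2m}\Big\} \tag{7}
$$

*and $p_-\le p_*$ w.h.p. For every deterministic $\eta\to0$, w.h.p. $\Omega_{p_*}$ has no trap.*

**Proof.** We choose deterministic $p_-$ and $p_+$ with $p_-\le p_*\le p_+$ w.h.p., and bound

$$
q=\Pr\{\mathrm{Bin}(\lceil(1-\eta)m\rceil,p_-)<r\}.
$$

Let $C_0\ge1$ be a large constant depending on $\varepsilon$.

**Case 1: $(1+\varepsilon)p_0m\ge C_0\log n$.** Take $p_-=(1+\varepsilon)p_0$ and $p_+=1$. By (1), the binomial mean in $q$ is at least $(1+\varepsilon/2)r$. It is also at least $\frac12C_0\log n$. Chernoff's inequality gives $q\le n^{-3}$.

**Case 2: $(1+\varepsilon)p_0m<C_0\log n$.** Now $r\le C_0\log n$. Put $\phi(p)=\Pr\{\mathrm{Bin}(m,p)<r\}$, and define $p_1$ by $\phi(p_1)=(\log n)/n$. Set

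$$
p_-=\max\{p_1,(1+\varepsilon)p_0\},\qquad p_+=C_1(\log n)/m=o(1).
$$

For a large constant $C_1$, Chernoff's inequality gives $\phi(p_+)\le n^{-2}$. Hence $p_-\le p_+$, and $p_*\le p_+$ w.h.p. The inequality $(1-p_1)^m\le\phi(p_1)$ gives (7).

The number of columns, or vertices of $K_n$, with degree below $r$ in $\Omega_{p_1}$ has mean $\log n$. For columns these events are independent. For two vertices of $K_n$, their covariance is

$$
p_1(1-p_1)\Pr\{\mathrm{Bin}(m-1,p_1)=r-1\}^2\le\frac{p_1}{1-p_1}\,\phi(p_1)^2.
$$

Chebyshev's inequality therefore gives $p_{\deg}>p_1$ w.h.p. Finally,

$$
q\le\phi(p_-)(1-p_-)^{-\eta m}\le n^{-1+o(1)}.
$$

**Counting traps.** Each connected component of a trap is itself a trap. It has at least two vertices, because $\Omega_{p_*}$ has minimum degree at least $r$. When $p_-\le p_*\le p_+$, such a component has a spanning tree in $\Omega_{p_+}$. Each of its vertices also has fewer than $r$ outside neighbors in $\Omega_{p_-}$.

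For a fixed vertex set, the internal edges and the outgoing edges of its different vertices are disjoint families, hence independent. Each vertex has at least $(1-\eta)m$ possible outside neighbors. There are at most $2n$ vertices in all, so the expected number of such sets is at most

$$
\sum_{z\ge2}\binom{2n}{z}z^{z-2}p_+^{z-1}q^z\le\frac1{p_+}\sum_{z\ge2}(2e\,np_+q)^z=O(n^2p_+q^2).
$$

The last step uses $np_+q\to0$, which holds in both cases. The bound is $O(n^{-4})$ in Case 1. In Case 2 it is $n^{o(1)}/m$, which tends to zero because $n$ is polynomially bounded in $m$. ∎
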